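\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb R}
\newcommand{\wv}{\langle v\rangle}
\newcommand{\mm}{\mathcal M_\nu}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\sM}{\mathsf M}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}

\begin{document}

\title[Stationary flows with strong transonic shocks]{Stationary Boltzmann and ES-BGK flows with transonic shocks of arbitrary strength}
\author{Claude}
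\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Euler limit of stationary kinetic flows between two concentric spheres. The collision operator is the hard-sphere Boltzmann operator, or the ES-BGK operator with any parameter $-1/2\le\nu<1$, which includes the correct Prandtl number. Take any radial Euler flow that passes from supersonic to subsonic speed through a spherical shock. We show that the kinetic equation, with the boundary Maxwellians of this flow as inflow data, has uniformly bounded solutions for all small Knudsen numbers, and that they converge to the flow. There is no restriction on the strength of the shock. We also show that evaporation from a sphere into vacuum produces a supersonic expansion in the limit. The main difficulty is that no stability theory is available for strong shock layers. We replace it by an $L^\infty$ estimate for planar flows that depends only on their fluxes, and we locate the shock by entropy inequalities at the boundary.
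\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Boltzmann equation and the ES-BGK model:}
A gas with a short mean free path is expected to obey the compressible Euler equations, even when it contains shocks. The published derivations from the Boltzmann equation require the shocks to be weak. On the stationary side, Brull and Yun \cite{BrY} solved the ES-BGK model with the correct Prandtl number in a slab, when the Knudsen number is large. This paper concerns stationary flows at the opposite end, where the Knudsen number $\kappa$ tends to zero and a strong curved shock forms.

We consider
\begin{equation}\label{eq}
v\cdot\nabla_xf=\frac1\kappa Q(f),\qquad Q(f)=S_f-\omega_ff,\qquad 1<|x|<R,
\end{equation}
for $x,v\in\rr^3$ and two choices of $Q$.

\smallskip
\noindent{\bf(HS)} The hard-sphere operator:
\[
S_f(v)=\frac1{4\pi}\int_{\rr^3}\int_{\mathbb S^2}|v-v_*|f(v')f(v_*')\,d\sigma dv_*,\qquad
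\omega_f(v)=\int_{\rr^3}|v-v_*|f(v_*)\,dv_*,
\]
where $v'=\frac12(v+v_*+|v-v_*|\sigma)$ and $v_*'=v+v_*-v'$.

\smallskip
\noindent{\bf(ES)} The ES-BGK operator: $\omega_f=\omega(\rho,T)$ is any positive continuous function, and $S_f=\omega_f\mm(f)$. Here $\mm(f)$ is the Gaussian with the density $\rho$ and bulk velocity $U$ of $f$ and with covariance
\[
\mathcal T_\nu=(1-\nu)T\,\mathbb I+\nu\Theta,\qquad \rho\Theta=\int f\,(v-U)\otimes(v-U)\,dv,\qquad 3T=\operatorname{tr}\Theta .
\]
We allow $-1/2\le\nu<1$. The value $\nu=-1/2$ gives the Prandtl number $2/3$.

\smallskip
All solutions will be spherically symmetric: $f(Ox,Ov)=f(x,v)$ for $O\in O(3)$. We write $f(r,v)$ for $f(re_1,v)$. Thus $v=(v_1,v_\perp)$, where $v_1$ is the radial velocity, and $f(r,\cdot)$ is \emph{axisymmetric}: it depends only on $v_1$ and $|v_\perp|$.

\subsection{Notations:}
\begin{itemize}
\item $C,c$ are positive constants, $\wv=(1+|v|^2)^{1/2}$ and $\bar v=(-v_1,v_\perp)$. An integral without a differential is taken in $v$.
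\item Convergence in $L^1_\infty$ means convergence in $L^1(\wv^kdv)$ for every $k$.
\item For axisymmetric $f$ we have $U=ue_1$, $\Theta=\operatorname{diag}(\Theta_1,\Theta_\perp,\Theta_\perp)$ and $\mathcal T_\nu=\operatorname{diag}(T_1,T_\perp,T_\perp)$, with
\begin{equation}\label{T1}
T_1=\tfrac{1+2\nu}3\Theta_1+\tfrac{2(1-\nu)}3\Theta_\perp,\qquad T_\perp=\tfrac{1-\nu}3\Theta_1+\tfrac{2+\nu}3\Theta_\perp .
\end{equation}
Both are convex combinations. $M_f$ is the Maxwellian with the same $\rho,U,T$ as $f$.
\item With $\eta(a)=a\log a$, the fluxes of $f$ are
\[
j=\int v_1f,\qquad P=\int v_1^2f,\qquad E=\int v_1|v|^2f,\qquad \cH=\int v_1\eta(f).
\]
In the shell we set $(\cJ,\Pi,\cE,\Sigma)=r^2(j,P,E,\cH)$.
\item $H(a|b)=a\log(a/b)-a+b\ge0$, and $\cR(f|M)=\int v_1H(f|M)$ is the relative entropy flux. If $M$ is an axisymmetric Maxwellian, then $\cR(f|M)-\cH$ is an affine function of $(j,P,E)$.
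\end{itemize}

\begin{definition}
A \emph{mild solution} is a spherically symmetric $f\ge0$ with $\rho>0$ and $\sup\wv^kf<\infty$ for all $k$, such that $r\mapsto f(r,\cdot)$ is continuous into $L^1$ up to the boundary and \eqref{eq} holds in integrated form along almost every straight line.
\end{definition}

\subsection{Main result 1: transonic shocks}
The stationary radial Euler equations are
\begin{equation}\label{euler}
(r^2\rho u)'=0,\qquad \big(r^2\rho(u^2+T)\big)'=2r\rho T,\qquad \big(r^2\rho u(u^2+5T)\big)'=0 .
\end{equation}
A state is supersonic if $u^2>\frac53T$ and subsonic if $u^2<\frac53T$. A \emph{transonic shock flow} is a weak solution of \eqref{euler} on $[1,R]$ with $\rho,u,T>0$ that is continuous except for a jump at some $r_*\in(1,R)$, supersonic on $(1,r_*)$ and subsonic on $(r_*,R]$. There is exactly one for each sonic or supersonic inlet state and each $r_*$. These are the diverging nozzle flows of Courant and Friedrichs \cite{CF}. The Mach number ahead of the shock can take any value greater than one.

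\begin{theorem}\label{Main1}{\bf[Transonic shocks]}
Let $Q$ be {\rm(HS)} or {\rm(ES)}. Let $\sM(r)$ be the local Maxwellian of any transonic shock flow. Then there is $\kappa_0>0$ such that, for $0<\kappa<\kappa_0$, equation \eqref{eq} has a mild solution $f_\kappa$ with
\begin{equation}\label{bc1}
f_\kappa(1,v)=\sM(1,v)\quad(v_1>0),\qquad f_\kappa(R,v)=\sM(R,v)\quad(v_1<0),
\end{equation}
and the following properties.
\begin{enumerate}
\item For every $k$, $f_\kappa\le C_k\wv^{-k}$ with $C_k$ independent of $\kappa$.
\item As $\kappa\to0$, $f_\kappa(r)\to\sM(r)$ in $L^1_\infty$, uniformly on compact subsets of $[1,R]\setminus\{r_*\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
By symmetry, $f_\kappa$ is specularly reflected by the lateral wall of any cone with vertex at the origin. So the theorem also describes the flow in a conical nozzle. The data \eqref{bc1} are independent of $\kappa$, and the shock position is not imposed on the kinetic problem. It is recovered from the state at the exit.
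\end{remark}

\subsection{Main result 2: evaporation into vacuum}
We next put on the inner sphere the mixed boundary condition studied in \cite{BrY}, and let the outer sphere absorb all particles:
\begin{equation}\label{bc2}
\begin{split}
f(1,v)&=\delta_1f_L(v)+\delta_2M_w(v)\int_{w_1<0}|w_1|f(1,w)\,dw+\delta_3f(1,\bar v)\qquad(v_1>0),\\
f(R,v)&=0\qquad(v_1<0).
\end{split}
\end{equation}
Here $\delta_1>0$, $\delta_2,\delta_3\ge0$ and $\delta_1+\delta_2+\delta_3=1$. The Maxwellian $M_w$ is at rest, with $\int_{v_1>0}v_1M_w=1$. The datum $f_L$ is continuous and axisymmetric on $\{v_1\ge0\}$, is not identically zero, and satisfies $0\le f_L\le Ce^{-c|v|^2}$.

\begin{theorem}\label{Main2}{\bf[Evaporation into vacuum]}
Let $Q$ be {\rm(HS)} or {\rm(ES)}, and let $R>6/5$. For small $\kappa$, problem \eqref{eq}, \eqref{bc2} has a mild solution $f_\kappa$ satisfying the bounds in Theorem \ref{Main1}\,$(1)$. Every sequence $\kappa\to0$ has a subsequence along which $f_\kappa(r)$ converges in $L^1_\infty$, locally uniformly on $(1,5R/6]$. The limit is the local Maxwellian of a smooth, outgoing, supersonic solution of \eqref{euler}. In particular, its Mach number at $r=1+$ is at least one.
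\end{theorem}

We do not prove uniqueness, dynamical stability or a rate of convergence, and we use the spherical symmetry throughout. In Theorem \ref{Main2} we do not decide whether the Mach number at the surface equals one.

The usual route to an Euler limit is to build an approximate solution and to control the remainder by the stability of the shock layer. That stability is not known for strong shocks. We proceed instead through three observations.

First, a planar stationary flow with positive mass and energy fluxes obeys an $L^\infty$ bound that depends only on its boundary data and its fluxes, including the entropy flux (Proposition \ref{planar}). The bound does not depend on the length of the interval.

Second, this planar bound suffices in the shell. We use a fixed point map that makes the shell thinner when the solution becomes large. Its fixed points are exact solutions in possibly thinner shells. On the scale of the mean free path they look planar, so for small $\kappa$ they are never large and no thinning occurs.

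Third, compactness alone could leave the shock in a boundary layer. We therefore let the boundary data depend on the size of the supersonic region, in such a way that every wrong shock position violates an entropy inequality at the boundary. Near the right position the data are exactly \eqref{bc1}.

\subsection{Literature review}
For the stationary BGK model in a slab, Ukai \cite{Uk} treated large inflow data. The ES-BGK model at large Knudsen number was solved in \cite{BY} for $\nu>-1/2$ and in \cite{BrY} for $\nu\ge-1/2$. For the Boltzmann equation, Arkeryd and Nouri constructed large $L^1$ solutions in a slab \cite{AN1} and between cylinders \cite{AN3}, using the entropy production to control small velocities. The work closest to our compactness argument is \cite{AN2}. It studies the Milne problem and the hydrodynamic limit in a slab, for a collision operator truncated at large velocities and at small $|v_1|$.

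The Euler limit for smooth flows goes back to Nishida and to Caflisch; see \cite{Caf}. Weak shock profiles were constructed in \cite{CN}, and their positivity and stability were studied in \cite{LY}. Euler limits with shocks were obtained by Yu \cite{Yu}, by Huang, Wang, Wang and Yang \cite{HWWY}, and recently by Choe, Kang and Kim \cite{CKK}. In all three the shocks are planar and of small amplitude. The difficulty of large amplitudes is discussed in \cite{Z}. The supersonic expansion in Theorem \ref{Main2} was computed numerically for the BGK model by Sone and Sugimoto \cite{SS}.

We use several known tools. The representation of the gain term and its estimate at large velocities come from Carleman and Arkeryd \cite{Car,Ark}, and its compactness from Lions \cite{Li}. The moment inequality is Povzner's, in Bobylev's form \cite{Bob}. The comparison of gain and loss through the entropy production is used as in \cite{DL}. Entropy estimates for (ES) are due to \cite{ALPP,KLY}. Boundary entropy inequalities appear in \cite{DuL} for conservation laws and in \cite{BGH,BBW} for evaporation. Deducing bounds from a rescaled limit problem is the method of \cite{GS}.

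Section 2 collects facts about the collision terms and Maxwellian states. Section 3 sets up the fixed point scheme. Section 4 proves the planar estimate. In Section 5 we let $\kappa\to0$. Sections 6 and 7 prove Theorems \ref{Main1} and \ref{Main2}.

\section{Preliminaries}

\subsection{The collision terms}
For (HS), Jensen's inequality gives $\omega_f\ge\rho|v-U|$. Carleman's representation \cite{Car} reads
\begin{equation}\label{carl}
S_f(v)=c_0\int\frac{f(w)}{|v-w|}\int_{\mathsf E(v,w)}f(w')\,d\pi(w')\,dw .
\end{equation}
Here $c_0$ is an absolute constant, $\mathsf E(v,w)$ is the plane through $v$ orthogonal to $w-v$, and $d\pi$ is its area measure. The variables $w,w'$ play symmetric roles, and $|w|^2+|w'|^2\ge|v|^2$.

\begin{lemma}\label{gain}
Consider {\rm(HS)}, and let $f\ge0$ be bounded and rapidly decreasing.

\noindent$(1)$ If $\varphi\ge0$ is nondecreasing, then for almost every $v_1$,
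\[
\int S_f\,\varphi(|v|)\,dv_\perp\le2\rho\int\varphi(\sqrt2|v|)f .
\]
$(2)$ We have
\[
\wv^kS_f\le C_k\big(\sup\wv^kf\big)^{1/3}\Big(\int\wv^kf\Big)^{2/3}\operatorname*{ess\,sup}_{\mathsf E}\int_{\mathsf E}f\,d\pi ,
\]
where $\mathsf E$ ranges over planes.

\noindent$(3)$ There is an absolute integer $k_1>6$ with the following property. Suppose that $k\ge k_1$, $f\le N_6\wv^{-6}$, $\rho\ge1/N_6$ and $f\le N\wv^{-k}$. Then $S_f/\omega_f\le\frac12N\wv^{-k}$ for $|v|\ge V$, where $V$ depends only on $k$ and $N_6$.
\end{lemma}

\begin{proof}
(1) For a given pair $(v,v_*)$, the component $v_1'$ is uniformly distributed on an interval of length $|v-v_*|$. This length cancels the collision kernel. Also $|v'|\le\sqrt2\max(|v|,|v_*|)$.

(2) By symmetry we may restrict \eqref{carl} to $|w|\ge|w'|$, at the cost of a factor $2$. Then $\wv\le\sqrt2\langle w\rangle$. Now use $\int g(w)|v-w|^{-1}dw\le C\|g\|_\infty^{1/3}\|g\|_1^{2/3}$.

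(3) This time restrict to $|w'|\ge|w|$, and let $|v|\ge1$. If $|w|\le|v|/\sqrt k$, then $\langle w'\rangle^2\ge(1-1/k)\wv^2$ on the whole plane. The inner integral is then at most $CNk^{-1}\wv^{2-k}$, and this region contributes at most $C\rho Nk^{-1}\wv^{1-k}$, with $C$ absolute. If $|w|>|v|/\sqrt k$, we use $|w'|\ge|v|/\sqrt2$ and obtain the contribution $C_kNN_6\wv^{-2-k}$. Finally, $\omega_f\ge\rho|v-U|$ and $|U|\le CN_6^2$.
\end{proof}

We measure the size of a velocity profile $g$ by
\[
\fs(g)=\frac1{\rho_g}+\sup_v\frac{1+\wv^6S_g(v)}{\omega_g(v)},\qquad \fs(0)=\infty .
\]

\begin{lemma}\label{weak}
Let $\cB$ be the set of axisymmetric $g$ with $0\le g\le N_k\wv^{-k}$ for an unbounded set of exponents $k$, where the $N_k$ are given. Equip $\cB$ with the weak topology of $L^1$. Then $g\mapsto(S_g,\omega_g)$ is continuous from $\cB\setminus\{0\}$ to $C_{\rm loc}(\rr^3)^2$, and $\fs:\cB\to(0,\infty]$ is continuous. In particular, $\fs$ is bounded on each compact set $\cB\cap\{\rho\ge c\}$.
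\end{lemma}

\begin{proof}
Moments are continuous on $\cB$. A bounded $g$ with $\rho\ge c$ cannot concentrate near a point or a plane. Hence $\Theta\ge c\,\mathbb I$, and in case (HS) also $\omega_g\ge c\wv$. With \eqref{T1}, this settles (ES).

For (HS), the continuity of $\omega_g$ is clear. Polar coordinates around $v$ in \eqref{carl} give
\[
S_g(v)=c_0\int_{\mathbb S^2}X\,\mathcal FX\,dn,\qquad X(n)=\int_0^\infty g(v+tn)\,t\,dt .
\]
Here $\mathcal FX(n)$ is the integral of $X$ over the great circle orthogonal to $n$. The operator $\mathcal F$ is compact on $L^2(\mathbb S^2)$: its eigenvalues are $2\pi P_l(0)\to0$, where $P_l$ are the Legendre polynomials. If $g_i\rightharpoonup g$ and $v_i\to v$, the corresponding functions $X_i$ converge weakly in $L^2(\mathbb S^2)$. Thus $S_{g_i}(v_i)\to S_g(v)$. Lemma \ref{gain}\,(2) controls large velocities in the definition of $\fs$.
\end{proof}

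\subsection{Conservation laws and entropy}
For a mild solution and a smooth axisymmetric $\psi(v)$ of polynomial growth,
\begin{equation}\label{mom}
\frac d{dr}\Big(r^2\!\int v_1\psi f\Big)=\frac{r^2}\kappa\int\psi\,Q+r\int f\big(|v_\perp|^2\partial_{v_1}\psi-v_1v_\perp\cdot\nabla_{v_\perp}\psi\big).
\end{equation}
Consequently
\begin{equation}\label{cons}
\cJ\text{ and }\cE\text{ are constant},\qquad \Pi'=r\int|v_\perp|^2f\ge0 .
\end{equation}
In case (HS), define
\[
D(f)=\frac1{16\pi}\iiint|v-v_*|\,(ff_*-f'f_*')\log\frac{ff_*}{f'f_*'}\,d\sigma dv_*dv .
\]
In case (ES), define $D(f)=\min(\frac13,1-\nu)\,\omega_f\,d(f)$, where $d(f)=\int H(f|M_f)$. In both cases $D\ge0$, and $D(f)=0$ with $f\ne0$ only if $f$ is a Maxwellian \cite{CIP}.

\begin{lemma}\label{entropy}
For $a<b$ we have $\Sigma(a)-\Sigma(b)\ge\kappa^{-1}\int_a^br^2D\,dr$. For a bounded, rapidly decreasing solution of $v_1\partial_yf=Q(f)$, the fluxes $j,P,E$ are constant and $\cH(a)-\cH(b)\ge\int_a^bD\,dy$.
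\end{lemma}

\begin{proof}
(HS) Put $F=f+\varepsilon e^{-|v|^2}$ and integrate the equation for $\eta(F)$. Since $|\log F|\le C+|\log\varepsilon|+|v|^2$, we have $\int Q(f)\log F=-D(F)+O(\varepsilon|\log\varepsilon|)$. Let $\varepsilon\to0$ and apply Fatou's lemma.

(ES) By convexity, $\eta'(f)(\mm-f)\le\eta(\mm)-\eta(f)$. Let $G$ be the Gaussian with the same $\rho,U,\Theta$ as $f$, and put $d_1=\int H(f|G)\ge0$. Then
\begin{equation}\label{dd}
d=d_1+\frac\rho2\log\frac{T^3}{\det\Theta},\qquad \int\eta(f)-\int\eta(\mm)=d_1+\frac\rho2\log\frac{\det\mathcal T_\nu}{\det\Theta}.
\end{equation}
For $\nu\ge0$, the concavity of $\log\det$ shows that the second logarithm is at least $1-\nu$ times the first. For $\nu=-1/2$, the inequality
\[
(a+b)(b+c)(c+a)\ge\tfrac89(a+b+c)(ab+bc+ca)
\]
gives $\det\mathcal T_{-1/2}\ge T(\det\Theta)^{2/3}$. So the second logarithm is at least one third of the first. This extends to $-1/2\le\nu\le0$, because $\mathcal T_\nu$ is then a convex combination of $\mathcal T_{-1/2}$ and $T\mathbb I$.
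\end{proof}

\subsection{Maxwellian states}
We write an axisymmetric Maxwellian with $u>0$ as $M(j,K,m)$, where $K=E/j=u^2+5T$ and $m=u^2/T$. It is supersonic when $m>5/3$. Define
\[
b(m)=\sqrt{m(m+5)},\qquad p(m)=\frac{1+m}{b(m)},\qquad h(m)=2\log(m+5)-\tfrac12\log m .
\]
Direct computation gives
\begin{gather}
P=j\sqrt K\,p(m),\qquad \rho T=\frac{j\sqrt K}{b(m)},\qquad \cH=j\big(\log j-2\log K+h(m)+\text{const}\big),\label{fanno}\\
p'=\frac{3m-5}{2b^3},\qquad h'=b\,p'.\label{der}
\end{gather}
Thus $p$ and $h$ decrease on $(0,5/3)$ and increase on $(5/3,\infty)$. At most two Maxwellians share the fluxes $j>0,P,E$. If there are two, their parameters are $m>5/3$ and $m^*=(m+5)/(3m-1)<5/3$. The entropy jump
\begin{equation}\label{jump}
h(m)-h(m^*)\quad\text{is positive and increasing for }m>5/3,
\end{equation}
since it vanishes at $5/3$ and has derivative $(b(m)-b(m^*))p'(m)$.

For outgoing flows, \eqref{euler} says that $\cJ$ and $K$ are constant and that
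\begin{equation}\label{ode}
\frac d{dr}\,p(m(r))=\frac2{r\,b(m(r))} .
\end{equation}
By \eqref{der}, $h(m)-2\log r$ is constant on any interval where $m$ is continuous and not sonic. A shock replaces $m$ by $m^*$.

\begin{lemma}\label{states}
$(1)$ We have $\cR\big(M(j,K,m)\,|\,M(j,K,n)\big)=j\,\cI(m,n)$, where
\[
\cI(m,n)=\int_n^m(b(t)-b(n))\,p'(t)\,dt .
\]
If $m,n\le5/3$ and $m\ne n$, then $\cI(m,n)<0$. For fixed $m$, $\cI(m,n)\to-\infty$ as $n\to0$.

\noindent$(2)$ Let $M$ and $M_0$ be sonic or supersonic, with $u,u_0>0$. If $\cR(M|M_0)\le0$, then $M=M_0$.
\end{lemma}

\begin{proof}
(1) The coefficient of $v_1$ in $\log M(j,K,n)$ is $b(n)/\sqrt K$. So \eqref{fanno} gives
\[
\cR/j=h(m)-h(n)-b(n)(p(m)-p(n)),
\]
which is $\cI(m,n)$ by \eqref{der}. Both assertions follow, since $b(n)p(n)=1+n$ and $h(0+)=\infty$.

(2) Rescale velocities so that $T_0=1$, and put $t=\sqrt K$. By \eqref{fanno},
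\[
\cR(M|M_0)=j(\log j-1-W)+j_0,\qquad W=4\log t+u_0\,p(m)\,t-\tfrac12t^2-h(m)+\text{const}.
\]
The minimum over $j$ is $j_0-e^W$, attained only at $j=e^W$. The function $W$ is strictly concave in $t$. Its maximum is at the point $t(m)$ where $t-4/t=u_0p(m)$, and
\[
\frac d{dm}W(m,t(m))=\big(u_0t(m)-b(m)\big)p'(m).
\]
The inequality $t(m)>b/u_0$ is equivalent to $u_0^2(pb+4)>b^2$, that is, to $m<u_0^2=m_0$. Hence, on $m\ge5/3$, $W$ has its only maximum at $m=m_0$, $t=\sqrt{m_0+5}$. These are the parameters of $M_0$. There $\cR(M_0|M_0)=0$ gives $W=\log j_0$. So $\cR\ge0$, with equality only at $M_0$.
\end{proof}

\section{Approximation scheme and solution space}

We work in shells $1<r<1+\ell$, with $0\le\ell\le R-1$, under the boundary conditions
\begin{equation}\label{bc}
f(1,v)=\alpha f(1,\bar v)+G_0(v)\quad(v_1>0),\qquad f(1+\ell,v)=G_1(v)\quad(v_1<0).
\end{equation}
The data $(\alpha,G_0,G_1)$ range over a fixed set $\mathcal D$, compact for uniform convergence, on which
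\begin{equation}\label{data}
0\le\alpha\le1,\qquad 0\le G_0,G_1\le Ce^{-c|v|^2},\qquad G_0\ge g_0 .
\end{equation}
The functions $G_0,G_1,g_0$ are continuous and axisymmetric, and $g_0\ge0$ is fixed and not identically zero. When $\ell=0$, \eqref{bc} determines $f$:
\begin{equation}\label{zero}
f=G_1\quad(v_1<0),\qquad f(v)=\alpha G_1(\bar v)+G_0(v)\quad(v_1>0).
\end{equation}
By Lemma \ref{weak}, all functions \eqref{zero} satisfy $\fs\le A_1$ for some $A_1$.

Fix $A>A_1$. Let $C_k'$ be a bound for $\wv^k(G_0(v)+G_1(\bar v))$ over $\mathcal D$, and put $N_6=2A+C_6'$. For each integer $k\ge k_1$ we can choose $N_k\ge2C_k'$ so that
\begin{equation}\label{self}
g\le N_6\wv^{-6},\quad g\le N_k\wv^{-k},\quad \fs(g)\le2A\quad\Longrightarrow\quad S_g/\omega_g\le\tfrac12N_k\wv^{-k}.
\end{equation}
For (HS), use Lemma \ref{gain}\,(3) when $|v|\ge V$, and the bound $S_g/\omega_g\le2A$ when $|v|\le V$. For (ES), the parameters of $\mm(g)$ lie in a compact set determined by $N_6$.

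Let $\cB_A$ be the set of Lemma \ref{weak} with these constants. Its weak topology is induced by a norm $\sum_l2^{-l}|\int v_1\psi_lg|$, for suitable smooth axisymmetric $\psi_l$ with compact support. Our solution space is the convex set $\mathcal C_A=C([0,1];\cB_A)$. We identify $\xi\in[0,1]$ with the radius $1+\ell\xi$.

A \emph{boundary law} assigns to $(\ell,g)$ an element of $\mathcal D$, continuously on $[0,R-1]\times\mathcal C_A$ for each $A$. An \emph{$A$-solution} is a mild solution in a shell of thickness $\ell\in(0,R-1]$ that belongs to $\mathcal C_A$, satisfies $\max_r\fs(f(r))\le2A$, and obeys \eqref{bc} with the data assigned to $(\ell,f)$.

\begin{proposition}\label{fixed}
For every boundary law, every $A>A_1$ and every $\kappa>0$, there is an $A$-solution such that either $\ell=R-1$ or $\max_r\fs(f(r))>A$.
\end{proposition}

\begin{proof}
Let $\chi:[0,\infty]\to[0,1]$ be continuous, equal to $1$ on $[0,A]$ and to $0$ on $[2A,\infty]$. For $g\in\mathcal C_A$, put $\ell=(R-1)\chi(\max_\xi\fs(g(\xi)))$ and take the data assigned to $(\ell,g)$. If $\ell=0$, define $f=\Psi(g)$ by \eqref{zero}. Otherwise, let $f=\Psi(g)$ solve
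\[
\kappa\,v\cdot\nabla_xf=S_g-\omega_gf
\]
with \eqref{bc}. A backward ray reaches the outer sphere after at most one reflection at the inner sphere. So $f$ is given by Duhamel's formula along that ray.

The speed is constant along the ray. Hence $f$ is at most the supremum of $S_g/\omega_g$ at that speed, plus the two boundary terms. The definition of $\fs$ and \eqref{self} show that $f(r)\in\cB_A$.

The coefficients are continuous by Lemma \ref{weak}. So $f$ is continuous at every $(r,v)$ with $v_1\ne0$ whose ray is not tangent to the inner sphere. By \eqref{mom}, with $S_g-\omega_gf$ in place of $Q$, each function $\xi\mapsto\int v_1\psi_lf$ is Lipschitz uniformly in $g$. Thus $\Psi(\mathcal C_A)$ lies in a compact subset of $\mathcal C_A$.

Suppose $g_i\to g$. Then the thicknesses and the data converge. If $\ell>0$, the coefficients converge locally uniformly, and Duhamel's formula gives $\Psi(g_i)(\xi,v)\to\Psi(g)(\xi,v)$ for each $\xi$ and almost every $v$. If $\ell=0$, the same holds because the crossing time tends to zero for $v_1\ne0$. Hence $\Psi$ is continuous, and Schauder's theorem provides a fixed point. It cannot have $\ell=0$, since then $\fs\le A_1$ and $\chi=1$.
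\end{proof}

The next bounds do not involve $A$.

\begin{lemma}\label{flux}
If an $A$-solution has $\cJ,\cE\ge0$, then $\cJ,\cE,\Pi,|\Sigma|\le C$, with $C$ depending only on $\mathcal D$ and $R$.
\end{lemma}

\begin{proof}
Write $a(v)=f(1,\bar v)$ for $v_1>0$. At the inner sphere,
\[
\cE=\int_{v_1>0}v_1|v|^2\big(G_0-(1-\alpha)a\big),
\]
and similarly for $\cJ$. This bounds $\cJ$, $\cE$ and $(1-\alpha)\int_{v_1>0}v_1|v|^2a$. At the outer sphere the incoming mass and energy fluxes are bounded, hence so are the outgoing ones. The Cauchy--Schwarz inequality bounds $\Pi$ there, and \eqref{cons} bounds it everywhere. The inequality
\begin{equation}\label{eta}
\eta(a)\ge-|v|^2a-e^{-|v|^2}
\end{equation}
then gives $\Sigma(1+\ell)\ge-C$. At the inner sphere, convexity gives
\[
\eta(\alpha a+G_0)-\eta(a)\le-(1-\alpha)\eta(a)+G_0\big(C+\log(1+a)\big).
\]
Using \eqref{eta} and $\log(1+a)\le v_1a+\log(1+1/v_1)$, we find $\Sigma(1)\le C(1+\Pi(1))$. Finally, $\Sigma$ is nonincreasing.
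\end{proof}

\section{Uniform estimates for planar flows}

Let $I$ be a closed interval of positive length, bounded or not. A \emph{planar flow} is an axisymmetric solution $f\ge0$ of
\[
v_1\partial_yf=Q(f),\qquad y\in I,
\]
which is continuous into $L^1$ and has $\sup_{y,v}\wv^kf<\infty$ for every $k$. At the left endpoint of $I$, if there is one, we require the first condition in \eqref{bc}. At the right endpoint, if there is one, we require the second. The data belong to $\mathcal D$.

\begin{proposition}\label{planar}
Suppose that a planar flow satisfies
\[
\Lambda^{-1}\le j,E\le\Lambda,\qquad P\le\Lambda,\qquad |\cH|\le\Lambda .
\]
Then $\rho\ge\Lambda^{-3}$ and $f\le C_k\wv^{-k}$ for every $k$, where $C_k$ depends only on $k$, $\Lambda$, $\mathcal D$ and $\nu$.
\end{proposition}

In this section, all constants have this dependence. The qualitative bounds on $f$ serve only to make suprema finite. From $j^2\le\rho P$ and Lemma \ref{entropy} we have
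\begin{equation}\label{basic}
\rho\ge\Lambda^{-3},\qquad 0<u\le\Lambda^2,\qquad \rho\Theta_1\le\Lambda,\qquad \int_ID\,dy\le2\Lambda .
\end{equation}
We will repeatedly apply the following comparison principle to the two velocities $\pm v_1$.

\begin{lemma}\label{MP}
Let $z_\pm$ be bounded and locally absolutely continuous on $I$. Suppose that
\[
\pm z_\pm'\le q_\pm(y)(\mu-z_\pm)+e_\pm(y),
\]
where $\inf q_\pm>0$, $e_\pm\ge0$, and $\mu\ge0$ is constant. Suppose also that, for some $\beta\ge0$, we have $z_-\le\beta$ at the right endpoint and $z_+\le\max(z_-,0)+\beta$ at the left endpoint, whenever these exist. Then
\[
z_\pm\le\mu+2\beta+\int_I(e_++e_-)\,dy .
\]
\end{lemma}

\begin{proof}
Integrate the inequality for $z_--\mu$ from the right, and then that for $z_+-\mu$ from the left. An infinite end contributes nothing, because $z_\pm$ is bounded and $\inf q_\pm>0$.
\end{proof}

\subsection{The hard-sphere operator}
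We bound in turn the moments, the density and $f$ itself. Put
\[
a_k(y)=\int|v|^kf,\qquad \theta(V)=\sup_y\int_{|v|\ge V}f .
\]
We also use the mass coordinate $\tau$, defined by $d\tau=\rho\,dy$.

\begin{lemma}\label{moments}
For every $k\ge2$ and $V>0$, $\theta(V)\le C_kV^{-k}$. In particular, $a_k\le C_k$ for $k>2$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Fix $V,v_1>0$, and let $z_\pm=\int_{|v_\perp|\ge V}f(y,\pm v_1,v_\perp)\,dv_\perp$. Since $U$ lies on the axis, $\omega_f\ge\rho|v_\perp|$. Lemma \ref{gain}\,(1) therefore gives
\[
\pm v_1z_\pm'\le2\rho\,\theta(V/2)-\rho Vz_\pm .
\]
By Lemma \ref{MP}, $z_\pm\le2\theta(V/2)/V+Ce^{-cV^2}$. Let $0<\varepsilon<1$. If $|v|\ge2V$ and $|v_1|<\varepsilon V$, then $|v_\perp|\ge V$. Hence
\begin{equation}\label{weaktype}
\theta(2V)\le\sup_y\int_{|v_1|\ge\varepsilon V,\ |v|\ge2V}f+4\varepsilon\,\theta(V/2)+CVe^{-cV^2}.
\end{equation}
The first term is at most $P/(\varepsilon V)^2$. Multiply by $V^2$, take the supremum over $V$, and choose $\varepsilon$ small to absorb the second term. This gives $\theta(V)\le CV^{-2}$. It follows that
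\begin{equation}\label{low}
a_1\le C\sqrt\rho\le C\rho,\qquad \int_{|v|\le V}|v|^kf\le C_{k,V}\quad(k>2).
\end{equation}

\emph{Step 2.} Let $k\ge4$. We have $|v'|^2,|v_*'|^2=\frac12(|v|^2+|v_*|^2)(1\pm\lambda t)$, where $0\le\lambda\le1$ and $t$ is uniformly distributed in $[-1,1]$. By convexity, the average of $|v'|^k+|v_*'|^k$ is at most $\frac4{k+2}(|v|^2+|v_*|^2)^{k/2}$. Since $4/(k+2)<1$ and $a_{k-1}a_2\le a_ka_1$, we obtain
\[
\int|v|^kQ\le-c\rho\,a_{k+1}+Ca_1a_k .
\]
By \eqref{low}, the flux $\Phi=\int v_1|v|^kf$ thus satisfies
\begin{equation}\label{Phi}
\frac{d\Phi}{d\tau}\le-c\,a_{k+1}+C\le-c|\Phi|+C .
\end{equation}
The boundary conditions give $\Phi\le C$ at a left endpoint and $\Phi\ge-C$ at a right endpoint. Integrate \eqref{Phi} from the left for an upper bound, and from the right for a lower bound. We get $|\Phi|\le C$. Then \eqref{Phi} shows that $\int a_{k+1}\,d\tau\le C$ on every interval of $\tau$-length at most one.

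Now let $\tilde\Phi=\int|v_1||v|^kf$. The equation and \eqref{low} give $|d\tilde\Phi/d\tau|\le C(1+a_{k+1})$. Every interval of $\tau$-length one contains a point where $\tilde\Phi\le a_{k+1}\le C$. If $I$ is shorter than that, we use its right endpoint, where $\tilde\Phi\le\Phi+C$. Hence $\tilde\Phi\le C$ on $I$.

The first term in \eqref{weaktype} is now at most $C\varepsilon^{-1}V^{-k-1}$. The same absorption gives $\theta(V)\le C_kV^{-k-1}$. Intermediate exponents follow by interpolation.
\end{proof}

\begin{lemma}\label{density}
We have $\rho\le C$.
\end{lemma}

\begin{proof}
\emph{Step 1: the energy flux forces fast particles.} Let $\mathcal W=\{|v_1|\ge\gamma,\ |v|\le1/\gamma\}$. Then
\[
\Lambda^{-1}\le E\le\gamma^{1/2}a_{5/2}+\gamma a_4+\gamma^{-3}\int_{\mathcal W}f .
\]
Fixing $\gamma\in(0,1)$ small, we obtain at every $y$
\begin{equation}\label{hot}
\int_{\mathcal W}f\ge c,\qquad\text{and hence}\qquad \omega_f(v)\ge c\quad\text{for }|v_1|\le\gamma/2 .
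\end{equation}

\emph{Step 2: two consequences of the entropy production.} For a set $\mathcal P$ of pairs, put $\fc(\mathcal P)=\iint_{\mathcal P}|v-v_*|ff_*$. Suppose that, for each pair in $\mathcal P$, at least half of the directions $\sigma$ lead to a pair in $\mathcal P'$. For $L\ge2$ we have
\[
ff_*\le Lf'f_*'+\frac2{\log L}(ff_*-f'f_*')\log\frac{ff_*}{f'f_*'} .
\]
Integrate over these collisions, and exchange the velocities before and after collision in the first term on the right. This gives
\begin{equation}\label{pairs}
\fc(\mathcal P)\le2L\,\fc(\mathcal P')+\frac{16D}{\log L}.
\end{equation}

First take $\mathcal P=\rr^6$, $\mathcal P'=\{|v_1-v_{*1}|\ge\frac12|v-v_*|\}$ and $L=2$. With $J=\int|v_1|f$ we have $\fc(\mathcal P')\le4\rho J$. Also $\fc(\rr^6)\ge\rho(a_1-j)$. Therefore
\begin{equation}\label{iso}
a_1+\fc(\rr^6)/\rho\le C(J+D/\rho).
\end{equation}

Next take $\mathcal P=\{|v|\le\gamma/2\}\times\mathcal W$. For these pairs, $v_1'$ and $v_{*1}'$ are uniformly distributed on an interval of length at least $\gamma/2$. So we may take
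\[
\mathcal P'=\{|v|,|v_*|\ge\gamma/16,\ |v-v_*|\le2/\gamma\}.
\]
Lemma \ref{moments} and \eqref{hot} give $\fc(\mathcal P')\le C$ and $\fc(\mathcal P)\ge c\rho-C$. With $L=\sqrt\rho$, we find $D/\rho\ge c\log\rho$ whenever $\rho\ge\lambda_0$, for some constant $\lambda_0$. Since $\int(D/\rho)\,d\tau\le2\Lambda$, the sets $I_\lambda=\{\rho>\lambda\}$ satisfy
\begin{equation}\label{small}
\int_{I_\lambda}d\tau\le\frac C{\log\lambda}\qquad(\lambda\ge\lambda_0).
\end{equation}

\emph{Step 3.} By \eqref{iso},
\[
|dJ/d\tau|\le2\fc(\rr^6)/\rho\le C(J+D/\rho).
\]
By \eqref{small}, every point is within bounded $\tau$-distance either of a point with $\rho\le\lambda_0$ or of the right endpoint. In the first case $J\le\sqrt{\lambda_0P}$ there, and in the second $J\le j+C$. Gronwall's lemma gives $J\le C$ on $I$. Then \eqref{iso} yields
\begin{equation}\label{a1}
\int_{I_{\lambda_0}}a_1\,d\tau\le C .
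\end{equation}

\emph{Step 4.} Let $\bar\rho=\sup\rho$ and $F_\pm=\int f(y,\pm s,v_\perp)\,dv_\perp$, where $0<s\le\gamma/2$. By Lemma \ref{gain}\,(1) and \eqref{hot},
\[
\pm sF_\pm'\le C\rho\min(\rho,a_1/s)-cF_\pm .
\]
Lemma \ref{MP} gives $F_\pm\le C\bar\rho^2$. If we treat the source on $I_\lambda$ as the term $e_\pm$, it also gives
\[
F_\pm\le C\lambda^2+\frac Cs\int_{I_\lambda}(\bar\rho\,a_1/s)^{1/2}\,d\tau\le C\lambda^2+\frac{C\bar\rho^{1/2}}{s^{3/2}(\log\lambda)^{1/2}} .
\]
The last step uses the Cauchy--Schwarz inequality with \eqref{small} and \eqref{a1}. Use the first bound for $s<\varepsilon/\bar\rho$ and the second for $s\ge\varepsilon/\bar\rho$. Integration in $s$ gives
\[
\bar\rho\le\theta(\gamma/2)+C\lambda^2+C\varepsilon\bar\rho+\frac{C\bar\rho}{(\varepsilon\log\lambda)^{1/2}} .
\]
Choose $\varepsilon$ small, and then $\lambda$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{planar} for {\rm(HS)}]
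Let $s=\inf_y\int|v-U|f$. Then $0<s\le C$, where positivity follows from the qualitative bound on $f$. Moreover $\omega_f\ge s/2$, because $\omega_f\ge\rho|v-U|$ and $\omega_f\ge s-\rho|v-U|$. Put $\mathcal N_k=\sup_{y,v}\wv^kf$. We first bound $\mathcal N_k$ by a power of $s$, and then bound $s$ from below.

Lemmas \ref{gain}\,(1) and \ref{MP} give $\int\wv^2f\,dv_\perp\le C/s$. For an axisymmetric $g\ge0$ and any $t>0$,
\[
\int g\,dv_3\le2t\sup g+\frac1t\int|v_3|\,g\,dv_3\le2t\sup g+\frac1{\pi t}\int g\,dv_\perp .
\]
With $g=\wv^2f$ and the best $t$, we get $\int\wv^2f\,dv_3\le C(\mathcal N_2/s)^{1/2}$. Every plane can be rotated about the axis so as to be parallel to $e_3$. Integrating in its remaining direction gives $\int_{\mathsf E}f\,d\pi\le C(\mathcal N_2/s)^{1/2}$ for almost every plane. Lemma \ref{gain}\,(2) and Lemma \ref{MP}, the latter at fixed $v$, now give for $k\ge2$
\begin{equation}\label{Nk}
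\mathcal N_k\le C+Cs^{-3/2}\mathcal N_k^{5/6},\qquad\text{hence}\qquad \mathcal N_k\le C_ks^{-9}.
\end{equation}

Choose $y$ with $\int|v-U|f\le2s$, and let $B$ be the ball of radius $\sqrt s$ around $U$. Outside $B$ we have $\int|v_1|f\le C\sqrt s$. By Lemma \ref{density}, $u=j/\rho\ge c$. Suppose $s$ is small. Then $c\le v_1\le C$ on $B$, and $\int_Bv_1f\ge j/2$. Jensen's inequality gives
\[
\int_Bv_1\eta(f)\ge c\log(1/s)-C .
\]
By \eqref{eta} and \eqref{Nk},
\[
\int_{\rr^3\setminus B}|v_1||\eta(f)|\le C+C\sqrt s\,\log(1/s).
\]
Since $\cH\le\Lambda$, these estimates force $s\ge c$. Inequality \eqref{Nk} completes the proof.
\end{proof}

\subsection{The ES-BGK operator}
After a change of the variable $y$, we may assume $\omega_f=1$. Then $\int_Id\,dy\le C$. By \eqref{T1}, for all admissible $\nu$,
\begin{equation}\label{TT}
T_1\ge c\,\Theta_\perp,\qquad T_\perp\ge c\max(T,T_1).
\end{equation}
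At $\nu=-1/2$ we have $T_1=\Theta_\perp$, so it is the transverse temperature that must be bounded below. We write $\Gamma(v_1)$ for the Gaussian probability density with mean $u$ and variance $T_1$. Let $\mathcal A=\{y:\Theta_\perp\ge2\Theta_1\}$. By \eqref{dd} and \eqref{basic},
\begin{equation}\label{aniso}
\rho\le Cd\quad\text{on }\mathcal A,\qquad \rho T,\ \rho T_\perp\le2\Lambda\quad\text{off }\mathcal A .
\end{equation}

\begin{lemma}\label{temp}
We have $T\le C$. Moreover, $f\le Ce^{-c|v|^2}$ for $|v_1|\ge V_0:=2\Lambda^2+1$.
\end{lemma}

\begin{proof}
Let $T_*=1+\Lambda^4$, so that $\Theta_1\le T_*$. Put $X=\sup_y\rho(\Theta_\perp-T_*)_+$. For $B>0$, the function $W=\int(v_2^2-T_*-Bv_1^2)f\,dv_\perp$ solves
\[
v_1\partial_yW=(T_\perp-T_*-Bv_1^2)\,\rho\,\Gamma-W .
\]
Where the source is positive, we have $\Theta_\perp\ge T_\perp>T_*+Bv_1^2$. At such points
\[
\rho(T_\perp-T_*)\le X,\qquad Bv_1^2\le CX,\qquad T_1\ge c(1+Bv_1^2).
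\]
Lemma \ref{MP} therefore gives
\[
W\le CX(1+Bv_1^2)^{-1/2}\,\mathbf 1_{\{Bv_1^2\le CX\}}+Ce^{-cv_1^2}.
\]
Integrating in $v_1$, we find $X\le BP+C+CXB^{-1/2}\log(2+X)$. The choice $B=(2C\log(2+X))^2$ shows that $X\le C$. Hence $T\le C$.

For $|v_1|\ge V_0$ we have $|v_1-u|\ge|v_1|/2\ge1/2$, so that
\[
\mm(f)\le C\rho\,T_1^{-1/2}T_\perp^{-1}e^{-c/T_1}e^{-c|v|^2}\le C(1+d)\,e^{-c|v|^2}.
\]
Here we used \eqref{TT} and \eqref{aniso}. Since $d$ is integrable, Lemma \ref{MP} at fixed $v$ gives the second assertion.
\end{proof}

\begin{lemma}\label{spread}
There are constants $c,c'>0$ such that $\int_{|v_\perp|\ge c'}f\ge c$ on $I$.
\end{lemma}

\begin{proof}
Consider a point where $d\le\varepsilon$. For small $\varepsilon$ it lies outside $\mathcal A$, so $\rho T\le2\Lambda$. Write $M=M_f$ and $\zeta=(v-U)/\sqrt T$. Then
\begin{equation}\label{Hid}
\cH=j\Big(\log\frac{\rho}{(2\pi T)^{3/2}}-\frac32\Big)+\int v_1H(f|M)-\frac12\int(v_1-u)|\zeta|^2(f-M).
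\end{equation}
Split both integrals at $|v_1|=V\ge V_0$.

For $|v_1|\ge V_0$, both $f$ and $M$ are at most $Ce^{-c|v|^2}$, and $|\log M|+|\zeta|^2\le C\wv^2/T$. So the outer parts are at most $CT^{-1}e^{-cV^2}$.

The inner part of the first integral is at most $Vd$. For the second, we use Young's inequality
\begin{equation}\label{young}
\varphi f\le H(f|M)+M(e^\varphi-1)
\end{equation}
with $\varphi=\pm(v_1-u)|\zeta|^2\mathbf 1_{|v_1|\le V}/(8V)$. Since $|\varphi|\le|\zeta|^2/4$, we have $\int M(e^\varphi-1-\varphi)\le C\rho T/V^2$. The inner part is thus at most $CV$.

Now \eqref{Hid} gives $\log(1/T)\le CV+CT^{-1}e^{-cV^2}$. Taking $V=V_0+C\sqrt{\log_+(1/T)}$, we conclude that $T\ge c$.

Thus, at such points, $M$ lies in a fixed compact set of Maxwellians. Pinsker's inequality gives $\|f-M\|_1^2\le2\rho d$. After decreasing $\varepsilon$, $f$ therefore has mass at least $c$ in $\{v_1\ge1,\ |v_\perp|\ge1\}$.

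Since $\int d\,dy\le C$, every $y\in I$ lies within bounded distance to the right of a point $y_0$ which either has $d\le\varepsilon$ or is the left endpoint. In the second case $f(y_0,v)\ge g_0(v)$ for $v_1>0$. The lemma follows from $f(y,v)\ge e^{-(y-y_0)/v_1}f(y_0,v)$ for $v_1>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{planar} for {\rm(ES)}]
Apply \eqref{young} with $\varphi=\frac14|\zeta|^2\mathbf 1_{|v_\perp|\ge c'}$. By Lemma \ref{spread} and the bound $\mathbf 1_{|v_\perp|\ge c'}\le CT|\zeta|^2$, we get $c/T\le d+C\rho T$. With \eqref{aniso}, this gives $\rho\le C(1+d)$ on $I$.

Lemma \ref{spread} also gives $\Theta_\perp\ge c/\rho$. Hence $\rho\Gamma\le C\rho^{3/2}$. With $\bar\rho=\sup\rho$,
\[
\rho\Gamma\le C\min\big(\bar\rho^{3/2},\ 1+\bar\rho^{1/2}d\big).
\]
The marginal $F=\int f\,dv_\perp$ solves $v_1\partial_yF=\rho\Gamma-F$. So Lemma \ref{MP} gives
\[
F\le C\min\big(\bar\rho^{3/2},\ 1+\bar\rho^{1/2}/|v_1|\big).
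\]
Integrate this over $|v_1|\le V_0$, and use Lemma \ref{temp} elsewhere. We find $\bar\rho\le C+C\bar\rho^{1/2}\log(2+\bar\rho)$, so $\bar\rho\le C$.

Now $\rho,T_1,T_\perp$ are bounded above and below, and $u$ is bounded. Thus $\mm(f)\le Ce^{-c|v|^2}$, and Lemma \ref{MP} gives the same bound for $f$.
\end{proof}

\section{The limit of small Knudsen number}

Fix a boundary law and $A>A_1$. Let $f_i$ be $A$-solutions in shells $1<r<R_i$, with Knudsen numbers $\kappa_i\to0$. After passing to a subsequence, we assume that $R_i\to R_\infty$ and that the boundary data converge.

\begin{lemma}\label{blow}
Let $r_i\in[1,R_i]$ and $I_i=\{y:r_i+\kappa_iy\in[1,R_i]\}$. Along a subsequence, $I_i$ converges to a closed interval $I\ni0$, and there is $f\in C(I;\cB_A)$ such that
\[
f_i(r_i+\kappa_iy_i)\to f(y)\quad\text{almost everywhere and in }L^1_\infty,\quad\text{whenever }I_i\ni y_i\to y .
\]
If $I$ has positive length, $f$ is a planar flow with the limiting data. Otherwise $f$ is given by \eqref{zero}.
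\end{lemma}

\begin{proof}
By \eqref{mom}, the maps $y\mapsto f_i(r_i+\kappa_iy)$ are equicontinuous into the compact set $\cB_A\cap\{\rho\ge1/(2A)\}$. A subsequence converges locally uniformly in the weak topology. By Lemma \ref{weak}, the coefficients $S_{f_i}$ and $\omega_{f_i}$ then converge locally uniformly in $(y,v)$.

In the variables $(y,v)$, and with time measured in units of $\kappa_i$, the rays obey $\dot y=v_1$ and $\dot v=O(\kappa_i|v|^2)$. For $v_1\ne0$ they converge on bounded time intervals to the planar rays, including the reflection at a left endpoint. Since $\omega_{f_i}\ge1/(2A)$, times larger than $t$ contribute $O(e^{-t/(2A)})$ to Duhamel's formula. So that formula converges pointwise to the planar one. Dominated convergence finishes the proof.
\end{proof}

In particular, all four fluxes and the size $\fs$ pass to the limit in Lemma \ref{blow}.

\begin{proposition}\label{limit}
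Suppose that $R_\infty>1$ and $\cJ_i\to\cJ>0$. Along a subsequence, there are $K>0$ and $r_s\in[1,R_\infty]$ such that
\[
f_i(r)\to\hat M(r)=M(\cJ/r^2,K,m(r))\quad\text{in }L^1_\infty,
\]
locally uniformly on $(1,R_\infty)\setminus\{r_s\}$. The limit solves \eqref{euler}. It is supersonic on $(1,r_s)$, subsonic on $(r_s,R_\infty)$, and smooth on both intervals. If $M_i\to M$ are axisymmetric Maxwellians, then
\begin{equation}\label{ends}
\begin{split}
\cR(\hat M(1+)|M)&\le\liminf\cR(f_i(1)|M_i),\\
\cR(\hat M(R_\infty-)|M)&\ge\limsup\cR(f_i(R_i)|M_i).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
The functions $\Pi_i$ are uniformly Lipschitz, and the $\Sigma_i$ are bounded and nonincreasing. Along a subsequence, $\cE_i\to\cE$, $\Pi_i\to\Pi$ uniformly, and $\Sigma_i\to\Sigma$ pointwise on $(1,R_\infty)$.

Let $r$ be a point of continuity of $\Sigma$, and let $r_i\to r$. Any planar flow given by Lemma \ref{blow} has the constant entropy flux $\Sigma(r)/r^2$. By Lemma \ref{entropy} and continuity, it is a Maxwellian at every $y$. Its four fluxes are $(\cJ,\Pi(r),\cE,\Sigma(r))/r^2$. By \eqref{fanno} and \eqref{jump}, they determine it uniquely. Hence $f_i(r_i)\to\hat M(r)$, with $K=\cE/\cJ$.

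Passing to the limit in \eqref{cons} gives \eqref{euler}, that is, \eqref{ode}. So $p(m(r))=\Pi(r)/(\cJ\sqrt K)$ is continuous and strictly increasing. Since $p$ is minimal at $5/3$, no interior state is sonic. Also $h(m(r))-2\log r$ is nonincreasing, because it differs from $\Sigma/\cJ$ by a constant.

Suppose a subsonic continuity point lay to the left of a supersonic one. By bisection, there would be such pairs converging to an interior point. Across these pairs $h(m)$ would increase by a fixed positive amount, by \eqref{jump}. This contradicts the monotonicity. So there is a single point $r_s$ of transition, possibly an endpoint. On each side of it, $m$ is a smooth function of $\Pi$, and \eqref{ode} gives smoothness.

Finally, \eqref{ends} follows from $\Sigma_i(1)\ge\Sigma_i(r)\ge\Sigma_i(R_i)$ and the convergence of the other three fluxes.
\end{proof}

We now show that the shell is not thinned.

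\begin{proposition}\label{full}
Suppose that the boundary law has the following property, for some $c_1>0$ independent of $A$.
\begin{itemize}
\item[{\rm(F)}] Every sequence of $A$-solutions with $\kappa_i\to0$ satisfies $\liminf\min(\cJ_i,\cE_i)\ge c_1$.
\end{itemize}
Then there are $A$ and $\kappa_0>0$ such that, for each $\kappa<\kappa_0$, an $A$-solution exists in the full shell $1<r<R$.
\end{proposition}

\begin{proof}
By (F) and Lemma \ref{flux}, every planar flow arising in Lemma \ref{blow} satisfies the hypotheses of Proposition \ref{planar} with a constant $\Lambda$ independent of $A$. That proposition and Lemma \ref{weak} give $\fs\le A_2$ for all these flows, where $A_2$ is independent of $A$. Choose $A>\max(A_1,A_2)$.

If the conclusion failed, Proposition \ref{fixed} would give $A$-solutions with $\kappa_i\to0$ and points $r_i$ with $\fs(f_i(r_i))>A$. Lemma \ref{blow} would then give $\fs(f(0))\ge A$. But $\fs(f(0))\le A_2$ if $I$ has positive length, and $\fs(f(0))\le A_1$ otherwise.
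\end{proof}

\section{Proof of Theorem \ref{Main1}: the transonic shock}

\subsection{The boundary law}
Write $M_0=\sM(1)=M(\cJ_0,K_0,m_0)$, where $m_0\ge5/3$. Let $m_+(r)$ be the shock-free supersonic flow issuing from $M_0$, so that
\[
h(m_+(r))=h(m_0)+2\log r .
\]
If a shock is placed at $s\in(1,R)$, the subsonic exit value $n(s)$ satisfies
\[
h(n(s))=h(m_0)+2\log R-\big[h(m_+(s))-h(m_+(s)^*)\big].
\]
The bracket increases with $s$ by \eqref{jump}, and $h$ decreases on $(0,5/3)$. So $n(s)$ is strictly increasing. We have $\sM(R)=M(\cJ_0/R^2,K_0,n(r_*))$. By Lemma \ref{states}\,(1), we can fix $n_0\in(0,n(r_*))$ such that
\begin{equation}\label{n0}
\cI(m_+(R),n_0)<0 .
\end{equation}

We measure the supersonic region of $g\in\mathcal C_A$ by
\[
Z(\ell,g)=\int_1^{1+\ell}\Big(\max(j,0)^2-\tfrac53\rho^2T\Big)_+dr .
\]
The quantity $\rho^2T$ is a polynomial in the moments of $g$, so $Z$ is continuous. For the Euler flow with inlet $M_0$ and a shock at $s$, its value is
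\[
Z_s=\int_1^s\rho^2T\,(m_+-\tfrac53)\,dr ,
\]
which is strictly increasing in $s\in[1,R]$. Choose continuous functions $\alpha:[0,\infty)\to[0,1]$ and $N:[0,\infty)\to[n_0,5/3]$, with $N$ nonincreasing, such that
\[
\begin{gathered}
\alpha=1\ \text{ near }0,\qquad N(0)=5/3,\qquad N(Z_R)=n_0,\\
\alpha=0\ \text{ and }\ N=n(r_*)\quad\text{near }Z_{r_*}.
\end{gathered}
\]
Our boundary law is
\begin{equation}\label{law}
\alpha=\alpha(Z),\qquad G_0(v)=M_0(v)-\alpha M_0(\bar v),\qquad G_1=M(\cJ_0/R^2,K_0,N(Z)).
\end{equation}
It satisfies \eqref{data} with $g_0=M_0(v)-M_0(\bar v)$, which is positive for $v_1>0$. When $Z$ is near $Z_{r_*}$, it is exactly \eqref{bc1}.

\begin{lemma}\label{walls}
Every $A$-solution satisfies
\[
\cR(f(1)|M_0)\le0,\qquad \cR(f(1+\ell)|G_1)\ge0 .
\]
If $\alpha=1$, then $\cJ=\cJ_0$ and $\cE=\cJ_0K_0$.
\end{lemma}

\begin{proof}
The second inequality holds because $H(f|G_1)=0$ for $v_1<0$ at the outer sphere. For $v_1>0$, put $e=f(1,\bar v)-M_0(\bar v)$. Then $f(1,v)=M_0(v)+\alpha e$.

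The function $H(a+e|a)$ is convex in $e$ and vanishes at $e=0$. It is nonincreasing in $a$, since its derivative in $a$ is $\log(1+e/a)-e/a$. As $M_0(v)\ge M_0(\bar v)$, we get
\[
H\big(f(1,v)|M_0(v)\big)\le H\big(M_0(v)+e\,|\,M_0(v)\big)\le H\big(f(1,\bar v)|M_0(\bar v)\big).
\]
This proves the first inequality. If $\alpha=1$, then $f(1,\cdot)-M_0$ is even in $v_1$ and carries no flux of mass or energy.
\end{proof}

\subsection{Existence}
We verify (F). Take $A$-solutions with $\kappa_i\to0$. Pass to a subsequence along which $R_i$, $\cJ_i$, $\cE_i$ and the values $Z_i$ converge, with $Z_i\to Z_\infty$.

If $Z_\infty=0$, then $\alpha=1$ for large $i$, and Lemma \ref{walls} gives the fluxes.

If $Z_\infty>0$, the definition of $Z$ forces $R_\infty>1$ and $\cJ>0$. So Proposition \ref{limit} applies, and $r_s>1$ because $Z_\infty>0$. Thus $\hat M(1+)$ is sonic or supersonic. By \eqref{ends} and Lemma \ref{walls}, $\cR(\hat M(1+)|M_0)\le0$. Lemma \ref{states}\,(2) gives
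\begin{equation}\label{inlet}
\hat M(1+)=M_0 .
\end{equation}

In both cases $\cJ_i\to\cJ_0$ and $\cE_i\to\cJ_0K_0$. Hence (F) holds. Proposition \ref{full} provides $A$-solutions $f_\kappa$ of \eqref{eq}, \eqref{law} in the full shell, for one fixed $A$. Since $f_\kappa(r)\in\cB_A$, they satisfy assertion (1) of the theorem.

\subsection{Position of the shock}
Let $\kappa_i\to0$, and apply Proposition \ref{limit} to $f_i=f_{\kappa_i}$. The limit has $\cJ=\cJ_0$ and $K=K_0$. If $r_s>1$, then $Z_\infty>0$ and \eqref{inlet} holds. So in every case $Z_\infty=Z_{r_s}$. By \eqref{ends} and Lemma \ref{walls},
\begin{equation}\label{exit}
\cI\big(m(R-),N(Z_{r_s})\big)\ge0 .
\end{equation}
If $r_s=R$, then $m(R-)=m_+(R)$ and $N=n_0$, contradicting \eqref{n0}.

So $r_s<R$. Since $h(m(r))$ increases on $(r_s,R)$, we have $m(R-)<5/3$. Lemma \ref{states}\,(1) turns \eqref{exit} into
\[
m(R-)=N(Z_{r_s}).
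\]
This excludes $r_s=1$, since $N(0)=5/3$. Therefore $1<r_s<R$ and $n(r_s)=N(Z_{r_s})$. The left side is strictly increasing in $r_s$, the right side is nonincreasing, and they agree at $r_*$. Hence $r_s=r_*$ and $\hat M=\sM$.

The limit does not depend on the subsequence. So $Z\to Z_{r_*}$ as $\kappa\to0$, and for small $\kappa$ the functions $f_\kappa$ satisfy \eqref{bc1}.

It remains to prove convergence up to the two spheres. The fluxes $j,P,E$ of $f_\kappa(1)$ converge to those of $M_0$. So Lemma \ref{walls} gives $\limsup\Sigma_\kappa(1)\le\Sigma(1+)$. In the same way, $\liminf\Sigma_\kappa(R)\ge\Sigma(R-)$. By monotonicity, $\Sigma_\kappa\to\Sigma$ uniformly on compact subsets of $[1,R]\setminus\{r_*\}$.

Now let $r_i\to r\ne r_*$, where $r$ may be an endpoint. The planar flow of Lemma \ref{blow} has constant entropy flux. It is therefore the Maxwellian with the four fluxes of $\sM(r)$. Thus $f_i(r_i)\to\sM(r)$, which proves assertion (2).\qed

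\section{Proof of Theorem \ref{Main2}: evaporation into vacuum}

Put $J_L=\int_{v_1>0}v_1f_L$ and $J^-=\int_{v_1<0}|v_1|g(1,v)$, where $g(1,\cdot)$ is the value of $g$ on the inner sphere. We use the boundary law
\[
\alpha=\delta_3,\qquad G_0=\delta_1f_L+\delta_2\min(J^-,J_L)M_w,\qquad G_1=0 .
\]
It satisfies \eqref{data} with $g_0=\delta_1f_L$.

No particles enter through the outer sphere. So every $A$-solution has $\cJ,\cE\ge0$, and the Cauchy--Schwarz inequality at the outer sphere gives
\begin{equation}\label{vac}
\Pi(1+\ell)^2\le\cJ\cE .
\end{equation}
At the inner sphere,
\[
\cJ=\delta_1J_L+\delta_2\min(J^-,J_L)-(\delta_1+\delta_2)J^- .
\]
Since $\cJ\ge0$, we have $J^-\le J_L$. Hence every $A$-solution satisfies the condition \eqref{bc2} at the inner sphere.

By \eqref{cons},
\[
\Pi(1+\ell)\ge\Pi(1)\ge\delta_1\int_{v_1>0}v_1^2f_L>0 .
\]
Together with \eqref{vac} and the upper bounds of Lemma \ref{flux}, this proves (F). Proposition \ref{full} gives the solutions and their uniform bounds. Proposition \ref{limit} gives a limit $\hat M$ with a transition radius $r_s$.

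Suppose $r_s<R$. By \eqref{vac}, $p(m(R-))\le1$, which means $m(R-)\ge1/3$. On the subsonic interval $(r_s,R)$ the quantity $h(m)-2\log r$ is constant, and $h(m)\ge h(5/3)$. Therefore
\[
\frac R{r_s}\le\exp\frac{h(1/3)-h(5/3)}2=\frac45\cdot5^{1/4}<\frac65 .
\]
In every case $r_s>5R/6>1$. So the limit is smooth and supersonic on $(1,5R/6]$.\qed

\end{document}
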